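\documentclass[12pt]{article}
\usepackage[top=2.25cm, bottom=2.25cm, left=2.25cm, right=2.25cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cB}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title{On the Bollob\'as--Thomason conjecture for judicious partitions of hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study partitions of an $r$-uniform hypergraph with $m$ edges into $r$ classes, each of which meets a large share of the edges. We prove the following.
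\begin{enumerate}
\item
For every $r\ge2$ and every $m$, there is a partition in which each class meets at least $rm/(2r-1)$ edges. The same holds for weighted hypergraphs.

\item
If the hypergraph is simple, each class can be made to meet at least $\frac{r+2}{2r+2}m-O_r(m^{r/(r+1)})$ edges.

\item
For simple hypergraphs with $m\to\infty$, the largest proportion of edges that can be guaranteed to every class is $1/2+\Theta(r^{-1/2})$.
\end{enumerate}

The first statement is best possible and settles a conjecture of Bollob\'as and Thomason in full. The second improves a recent bound of Lin and Zeng for $r=4$. The construction behind the third disproves a conjecture of Bollob\'as and Scott for every $r\ge17$.
\end{abstract}

\section{Introduction}

In the Max-Cut problem a partition is judged by one number, the count of crossing edges, and a random partition already comes close to the sharp bound of Edwards \cite{Edwards73}. A judicious partitioning problem instead imposes a requirement on every class at once. Averaging is then not enough, since a few vertices of large degree can make the classes of a random partition very unequal. We refer to \cite{BS2002} for a survey.

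This paper concerns partitions in which every class meets many edges, where a set \emph{meets} an edge if it contains at least one of its vertices. We call an $r$-uniform hypergraph an \emph{$r$-graph}. The central problem is the following conjecture (see \cite{BRT1993,BS2000}).

\begin{conjecture}[Bollob\'as and Thomason]\label{conj:BT}
Let $r\ge2$. The vertices of any $r$-graph with $m$ edges can be split into $r$ classes so that no class meets fewer than
\[
 \frac{rm}{2r-1}
\]
edges.
\end{conjecture}

The constant cannot be raised: in an $r$-partition of the complete $r$-graph on $2r-1$ vertices, some class has at most one vertex. The case $r=2$ follows from a maximum cut, and Haslegrave \cite{Haslegrave2012} proved the case $r=3$. Recently, Lin and Zeng \cite{LZ1} obtained the bound $37m/64-O(m^{8/9})$ for simple $4$-graphs, which gives the case $r=4$ for large $m$.

For general $r$, the bound $(1-1/e)m/3$ of Bollob\'as, Reed and Thomason \cite{BRT1993} was raised to $0.27m$ by Bollob\'as and Scott \cite{BS2000}, and to $rm/(3r-4)$ for $r\ge4$ by Haslegrave \cite{Haslegrave2014}. In a second paper, Lin and Zeng \cite{LZ2} reached $(11-\sqrt{13})m/18\approx0.41m$, which is the best previous bound for $r\ge8$. Our main result proves the conjecture in a stronger form, allowing weights, fewer classes and unequal demands.

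\begin{theorem}\label{thm:main}
Let $r\ge2$ and $1\le k\le r$ be integers, and let $c_1,\ldots,c_k\in(0,1]$ satisfy
\[
 \sum_{i=1}^k\frac{c_i}{r-(r-1)c_i}\le1.
\]
Then every nonnegatively weighted $r$-graph $H$ of total weight $m$ has a partition $V(H)=V_1\cup\cdots\cup V_k$ in which $V_i$ meets edges of total weight at least $c_im$, for every $i$.
\end{theorem}

For $c_i=r/(r+k-1)$ each term of the sum equals $1/k$, so we obtain the following.

\begin{corollary}\label{cor:main}
For $2\le k\le r$, every $r$-graph with $m$ edges has a $k$-partition in which each class meets at least
\[
 \frac{rm}{r+k-1}
\]
edges. In particular, Conjecture~\ref{conj:BT} holds for all $r$ and all $m$.
\end{corollary}

The extremal example above has a bounded number of edges, so one expects more for large simple hypergraphs. Bollob\'as and Scott conjectured that the value given by a random partition can be attained asymptotically. For $r$ classes their conjecture reads as follows.

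\begin{conjecture}[Bollob\'as and Scott \cite{BS2000}; see \cite{ST2020}]\label{conj:BS}
For fixed $r$, every simple $r$-graph with $m$ edges has an $r$-partition in which each class meets at least
\[
 \left(1-\Bigl(1-\frac1r\Bigr)^r\right)m-o(m)
\]
edges.
\end{conjecture}

For $r=3$, Ma and Yu \cite{MY2012} obtained the constant $0.65$, and Spink and Tiba \cite{ST2020} proved the conjectured $19/27$. For $r=4$, the best constant was the $37/64$ of \cite{LZ1}. We prove two lower bounds for general $r$.

\begin{theorem}\label{thm:large}
Fix $r\ge2$, and let $H$ be a simple $r$-graph with $m$ edges.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H$ has an $r$-partition in which each class meets at least $\frac{r+2}{2r+2}m-O_r(m^{r/(r+1)})$ edges.
\item $H$ has an $r$-partition in which each class meets at least $\bigl(\frac12+\frac1{40\sqrt r}\bigr)m-o(m)$ edges.
\end{enumerate}
\end{theorem}

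For $r=4$, part (i) gives $3m/5-O(m^{4/5})$, improving both the constant and the error term in \cite{LZ1}. Part (ii) is sharp up to the factor in front of $r^{-1/2}$, as the next result shows.

\begin{theorem}\label{thm:upper}
For every $r\ge3$, there are simple $r$-graphs with arbitrarily large numbers $m$ of edges in which every $r$-partition has a class meeting at most
\[
 \left(\frac12+\frac1{\sqrt{2r}}\right)m
\]
edges. Moreover, Conjecture~\ref{conj:BS} is false for every $r\ge17$.
\end{theorem}

We do not decide Conjecture~\ref{conj:BS} for $4\le r\le16$.

To prove Theorem~\ref{thm:main}, we choose a random edge and give one of its vertices to each class. We then order the vertices outside this edge at random and fill the classes one after another. A symmetry argument shows that this succeeds with positive probability whenever the expected filling times, each computed in the original hypergraph, have sum less than one. Starting the classes from $r$ prescribed vertices with large mutual overlap is an idea of Lin and Zeng \cite{LZ2}, who select them by maximizing a quadratic potential. Taking them from a random edge instead gives an exact formula for the expected filling time.

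\section{Preliminaries}

Let $H$ be a finite $r$-graph on $V$ with nonnegative edge weights $w(e)$ of total weight $1$. For $S\subseteq V$ and $v\in V$, write $S+v=S\cup\{v\}$. Let $d(S)$ be the total weight of the edges meeting $S$, and put
\[
 u(S)=1-d(S),\qquad d(v\mid S)=d(S+v)-d(S).
\]
Thus $d(v\mid S)$ is the weight of the edges that contain $v$ and miss $S$. Counting incidences on the edges that miss $S$, as in \cite{Haslegrave2014,LZ2}, gives
\begin{equation}\label{eq:count}
 0\le d(v\mid S)\le u(S),\qquad \sum_{v\in V}d(v\mid S)=r\,u(S).
\end{equation}

A \emph{down-set} is a family of sets closed under taking subsets. In our applications it consists of the sets that meet too few edges. For a family $\cB$ of subsets of a finite set $W$, let
\[
 \mu_p(\cB)=\sum_{S\in\cB}p^{|S|}(1-p)^{|W|-|S|},
 \qquad
 \tau(\cB)=\int_0^1\mu_p(\cB)\,dp.
\]
Let $R_p$ be the random subset of $V$ containing each vertex independently with probability $p$. For a down-set $\cB$ on $V$, define
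\[
 a_{\cB}(S)=\sum_{v:\,S+v\in\cB}d(v\mid S),
 \qquad
 \sigma(\cB)=\int_0^1\frac{\E\,a_{\cB}(R_p)}{(1-p)^r}\,dp.
\]
Note that $a_{\cB}(S)=0$ for $S\notin\cB$. For $S\in\cB$, let $N_{\cB}(S)$ be the number of vertices $v$ with $S+v\notin\cB$. By \eqref{eq:count},
\begin{equation}\label{eq:aN}
 a_{\cB}(S)\ge\bigl(r-N_{\cB}(S)\bigr)u(S).
\end{equation}
Finally, write $(x)_+=\max\{x,0\}$, and for $\Psi:2^V\to\mathbb R$ put
\[
 D\Psi(S)=\sum_{v\in V}\bigl(\Psi(S)-\Psi(S+v)\bigr).
\]

\section{Judicious partitions of weighted $r$-graphs}

This section is devoted to Theorem~\ref{thm:main}. We begin with a lemma on cross-dependent families, a subject going back to Kleitman \cite{Kleitman1968}; see also \cite{FK2019}. Its proof rests on the familiar fact that, at any stopping time, the next cards of a shuffled deck are distributed like the bottom cards. The lemma may well be known, and we include the proof.

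\begin{lemma}\label{lem:packing}
Let $\cB_1,\ldots,\cB_k$ be down-sets on a finite set $W$. If $\sum_{i=1}^k\tau(\cB_i)<1$, then there are pairwise disjoint sets $S_1,\ldots,S_k\subseteq W$ with $S_i\notin\cB_i$ for every $i$.
\end{lemma}

\begin{proof}[\bf Proof.]
Let $n=|W|$, and let $x_1,\ldots,x_n$ be a uniformly random ordering of $W$. For $0\le j\le n$, let $Z_j$ be the set of its last $j$ elements. Since $\int_0^1p^j(1-p)^{n-j}\,dp=1/\bigl((n+1)\binom nj\bigr)$, we have
\begin{equation}\label{eq:beta}
 \sum_{j=0}^n\PP(Z_j\in\cB_i)=(n+1)\tau(\cB_i).
\end{equation}

Define $0=t_0\le t_1\le\cdots\le t_k\le n+1$ as follows. Let $t_i$ be the least integer $t$ with $t_{i-1}\le t\le n$ and $\{x_{t_{i-1}+1},\ldots,x_t\}\notin\cB_i$. If there is no such $t$, put $t_i=n+1$. When $t_k\le n$, the $k$ segments so obtained are the required sets. It therefore suffices to prove that $\E t_k<n+1$.

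Fix $i$ and $s\le n$. As $\cB_i$ is a down-set, on the event $t_{i-1}=s$ we have
\[
 t_i-t_{i-1}=\sum_{j=0}^{n-s}\mathbf 1\bigl[\{x_{s+1},\ldots,x_{s+j}\}\in\cB_i\bigr].
\]
The event $t_{i-1}=s$ is determined by $x_1,\ldots,x_s$. Given these elements, both $\{x_{s+1},\ldots,x_{s+j}\}$ and $Z_j$ are uniformly random $j$-subsets of the remaining elements. Also $t_i-t_{i-1}=0$ when $t_{i-1}=n+1$. Hence, by \eqref{eq:beta},
\[
 \E(t_i-t_{i-1})
 =\sum_{s=0}^n\sum_{j=0}^{n-s}\PP(t_{i-1}=s,\ Z_j\in\cB_i)
 \le(n+1)\tau(\cB_i).
\]
Summing over $i$ gives $\E t_k<n+1$.
\end{proof}

The next lemma starts the classes from a random edge.

\begin{lemma}\label{lem:edge}
Let $k\le r$, and let $\cB_1,\ldots,\cB_k$ be down-sets on $V$. If $\sum_{i=1}^k\sigma(\cB_i)<r$, then there is a partition $V=V_1\cup\cdots\cup V_k$ with $V_i\notin\cB_i$ for every $i$.
\end{lemma}

\begin{proof}[\bf Proof.]
For a down-set $\cB$ on $V$, an edge $e$ and a vertex $z\in e$, consider the down-set
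\[
 \cB^{e,z}=\{S\subseteq V\setminus e:S+z\in\cB\}
\]
on $V\setminus e$. Since $|e|=r$, for $p<1$ we have
\[
 \mu_p(\cB^{e,z})=(1-p)^{-r}\,\PP(R_p\cap e=\varnothing,\ R_p+z\in\cB).
\]
For every $S\subseteq V$, changing the order of summation gives
\[
 \sum_e w(e)\sum_{z\in e}\mathbf 1[S\cap e=\varnothing,\ S+z\in\cB]
 =\sum_{z:\,S+z\in\cB}d(z\mid S)=a_{\cB}(S).
\]
Consequently,
\begin{equation}\label{eq:sigma}
 \sum_e w(e)\sum_{z\in e}\tau(\cB^{e,z})=\sigma(\cB).
\end{equation}

Choose an edge $e$ with probability $w(e)$, and then choose distinct vertices $z_1,\ldots,z_k\in e$ uniformly at random. By \eqref{eq:sigma},
\[
 \E\sum_{i=1}^k\tau(\cB_i^{e,z_i})=\frac1r\sum_{i=1}^k\sigma(\cB_i)<1.
\]
Fix a choice for which the sum is less than $1$. Lemma~\ref{lem:packing} gives disjoint sets $S_i\subseteq V\setminus e$ with $S_i+z_i\notin\cB_i$. The sets $S_i+z_i$ are disjoint, and adding the unused vertices to one of them yields the required partition.
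\end{proof}

We bound $\sigma(\cB)$ by means of a potential function.

\begin{lemma}\label{lem:potential}
Let $\Psi,a:2^V\to[0,\infty)$ satisfy $D\Psi(S)\ge(r-1)\Psi(S)+a(S)$ for all $S\subseteq V$. Then
\[
 \int_0^1\frac{\E\,a(R_p)}{(1-p)^r}\,dp\le\Psi(\varnothing).
\]
\end{lemma}

\begin{proof}[\bf Proof.]
Let $F(p)=\E\Psi(R_p)$. Differentiating with respect to each inclusion probability, as in the Margulis--Russo formula, gives
\[
 F'(p)=\sum_{v\in V}\E\bigl[\Psi(R_p+v)-\Psi(R_p\setminus\{v\})\bigr].
\]
The event $v\notin R_p$ has probability $1-p$ and is independent of $R_p\setminus\{v\}$. Hence $(1-p)F'(p)=-\E\,D\Psi(R_p)$, and so
\[
 \frac{d}{dp}\,\frac{F(p)}{(1-p)^{r-1}}
 =\frac{(r-1)F(p)+(1-p)F'(p)}{(1-p)^r}
 \le-\frac{\E\,a(R_p)}{(1-p)^r}.
\]
Integrate over $[0,q]$, use $F(0)=\Psi(\varnothing)$ and $F(q)\ge0$, and let $q\to1$.
\end{proof}

In each application, $\Psi$ and $a$ vanish outside a down-set $\cB$. The hypothesis of Lemma~\ref{lem:potential} then only has to be checked for $S\in\cB$. We are ready to prove the main theorem.

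\begin{proof}[\bf Proof of Theorem~\ref{thm:main}.]
The case $m=0$ is trivial, so we may scale the weights to have $m=1$. For $c\in(0,1]$, let $\cB(c)=\{S:d(S)<c\}$. We show that
\begin{equation}\label{eq:key}
 \sigma(\cB(c))<\frac{rc}{r-(r-1)c}.
\end{equation}
The theorem then follows from Lemma~\ref{lem:edge} with $\cB_i=\cB(c_i)$.

Write $\cB=\cB(c)$ and $b=\max\{d(S):S\in\cB\}$, so that $0\le b<c$. Put
\[
 \Psi(S)=\bigl(b-d(S)\bigr)_+,\qquad \lambda=1-\frac{r-1}{r}\,b>0.
\]
Fix $S\in\cB$, and abbreviate $a=a_{\cB}(S)$ and $N=N_{\cB}(S)$. Adding $v$ to $S$ lowers $\Psi$ by $d(v\mid S)$ if $S+v\in\cB$, and by $\Psi(S)$ otherwise. Thus
\[
 D\Psi(S)=a+N\Psi(S).
\]
Since $\Psi(S)=b-d(S)\le b\,u(S)$, for $N\le r-1$ inequality \eqref{eq:aN} gives
\[
 (r-1-N)\Psi(S)\le\frac{r-1}{r}(r-N)\,b\,u(S)\le(1-\lambda)a.
\]
For $N\ge r$, the inequality $(r-1-N)\Psi(S)\le(1-\lambda)a$ is trivial. In both cases,
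\[
 D\Psi(S)\ge(r-1)\Psi(S)+\lambda a_{\cB}(S).
\]
Lemma~\ref{lem:potential} now yields $\lambda\sigma(\cB)\le\Psi(\varnothing)=b$. Hence
\[
 \sigma(\cB)\le\frac{rb}{r-(r-1)b}<\frac{rc}{r-(r-1)c},
\]
which proves \eqref{eq:key} and the theorem.
\end{proof}

\section{Judicious partitions of $r$-graphs with many edges}

We now prove Theorems~\ref{thm:large} and~\ref{thm:upper}.

\subsection{Lower bounds}

We separate the vertices by degree, following Bollob\'as and Scott \cite{BS1997}; the same step appears in \cite{LZ1,MY2012,ST2020}. Let $H$ be a simple $r$-graph with $m$ edges, where $m$ is large in terms of $r$, and put $\eta=m^{-1/(r+1)}$. Call a vertex \emph{light} if it lies in at most $\eta m$ edges, and \emph{heavy} otherwise. Let $L$ be the set of light vertices.

There are at most $r/\eta$ heavy vertices, so at most $(r/\eta)^r=r^r\eta m$ edges miss $L$. Delete these edges, and give each of the remaining $m'=(1-O_r(\eta))m$ edges weight $1/m'$. We apply the notation of Section~2 to this weighted $r$-graph. Every edge now meets $L$, and so for every $S\subseteq V$,
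\begin{equation}\label{eq:light}
 d(v\mid S)\le2\eta\quad\text{for } v\in L,
 \qquad
 \sum_{v\in L}d(v\mid S)\ge u(S).
\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{thm:large}(i).]
Put
\[
 c=\frac{r+2}{2r+2},\qquad
 \alpha=\frac{r+4}{r+2},\qquad
 \gamma=\frac{r-2}{(r+2)c}.
\]
Then $\alpha>1$, $0\le\gamma<2$ and $\alpha c+\gamma c^2=1$. Consider the polynomial
\[
 q(x)=(x+1-c)\bigl(r(\alpha-1)+(r+1)\gamma x\bigr)-(r-1)(\alpha x+\gamma x^2).
\]
Its coefficient of $x^2$ is $2\gamma$, and direct substitution gives
\[
 q(c)=0,\qquad q(0)=\frac{r^2}{(r+1)(r+2)}>\frac{r-2}{r+1}=2\gamma c^2.
\]
Therefore $q(x)=(c-x)\bigl(q(0)/c-2\gamma x\bigr)\ge0$ for $0\le x\le c$.

Let $\cB=\{S:d(S)<c-4\eta\}$, and define
\[
 \phi(S)=\bigl(c-4\eta-d(S)\bigr)_+,\qquad \Psi=\alpha\phi+\gamma\phi^2.
\]
Fix $S\in\cB$. Write $\phi,\Psi,u,a,N$ for $\phi(S),\Psi(S),u(S),a_{\cB}(S),N_{\cB}(S)$, and put $g_v=d(v\mid S)$. As $S+v\in\cB$ exactly when $g_v<\phi$,
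\[
 D\Psi(S)=(\alpha+\gamma\phi)a+\gamma\sum_{v:\,g_v<\phi}g_v(\phi-g_v)+N\Psi.
\]
We claim that
\begin{equation}\label{eq:drift-i}
 D\Psi(S)\ge(r-1)\Psi+(1-2\gamma\eta)a.
\end{equation}
This is clear if $N\ge r-1$, so suppose that $N<r-1$. The sum over $v$ above is at least $(\phi-2\eta)u$. This is trivial when $\phi\le2\eta$, and follows from \eqref{eq:light} otherwise. By \eqref{eq:aN}, we have $a\ge(r-N)u\ge u$. Hence
\[
 D\Psi(S)-(1-2\gamma\eta)a\ge(\alpha-1+\gamma\phi)(r-N)u+\gamma\phi u+N\Psi.
\]
The right-hand side is affine in $N$. At $N=r-1$ it is at least $(r-1)\Psi$. At $N=0$ it is at least $(r-1)\Psi+q(\phi)$, because $u\ge\phi+1-c$. Since $q(\phi)\ge0$, this proves \eqref{eq:drift-i}.

By Lemma~\ref{lem:potential},
\[
 (1-2\gamma\eta)\sigma(\cB)\le\Psi(\varnothing)\le1-4\alpha\eta<1-2\gamma\eta.
\]
Thus $\sigma(\cB)<1$. Lemma~\ref{lem:edge} gives an $r$-partition in which each class meets at least $(c-4\eta)m'=cm-O_r(m^{r/(r+1)})$ edges.
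\end{proof}

For part (ii), we let a few classes fall slightly short, and then supply them with light vertices taken from the other classes. We use McDiarmid's inequality \cite{McDiarmid1989}: if $X$ is a function of independent random variables, and changing the $i$th variable changes $X$ by at most $b_i$, then $\PP(X\le\E X-t)\le\exp\bigl(-2t^2/\sum_ib_i^2\bigr)$ for $t>0$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:large}(ii).]
Put $\eps=1/(40\sqrt r)$ and $c=1/2+\eps$. By part (i), we may assume that $\eps>1/(2r+2)$. Then $\sqrt r>19$, and so $\eps<1/700$. Define
\[
 f(S)=\frac56\,d(S)+\frac16\,d(S\setminus L),\qquad
 \phi(S)=\bigl(c-f(S)\bigr)_+,\qquad
 \Psi=\phi\cdot(1+u),
\]
and consider the down-sets $\cB=\{S:f(S)<c\}$ and $\cB'=\{S:f(S)<c-7\eps\}$. Since $f\ge\frac56(1-u)$, every $S\in\cB$ satisfies
\begin{equation}\label{eq:phi-u}
 0<\phi(S)\le\frac56\,u(S)-\frac13+\eps,
 \qquad\text{and hence}\qquad u(S)>\frac13.
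\end{equation}

\begin{claim}\label{clm:step}
For all $S\in\cB$ and $v\in V$,
\[
 \Psi(S)-\Psi(S+v)\ge d(v\mid S)\left(\frac{\Psi(S)}{u(S)}
 +(1-4\eps)\mathbf 1[S+v\in\cB]+7\eps\,\mathbf 1[S+v\in\cB']\right).
\]
\end{claim}

\begin{proof}
Write $g=d(v\mid S)$, $u=u(S)$, $\phi=\phi(S)$ and $\phi'=\phi(S+v)$. If $S+v\notin\cB$, the claim follows from $g\le u$. So assume that $S+v\in\cB$, and note that
\[
 \Psi(S)-\Psi(S+v)=(\phi-\phi')(1+u)+g\phi'.
\]
If $v$ is heavy, then $d(v\mid S\setminus L)\ge g$, so $\phi-\phi'\ge g$. The difference above is thus at least $g(1+u+\phi')$. By \eqref{eq:phi-u},
\[
 1+u+\phi'-\frac{\Psi(S)}{u}\ge\frac{(1+u)(2+u)}{6u}-4\eps+\phi'\ge1-4\eps+\phi',
\]
where the last step uses $(1-u)(2-u)\ge0$. This suffices, as $\phi'>7\eps$ when $S+v\in\cB'$.

If $v$ is light, then $\phi-\phi'=\frac56g\le2\eta$, and the difference equals $g\bigl(\frac56(1+u)+\phi'\bigr)$. By \eqref{eq:phi-u} and the AM--GM inequality,
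\[
 \frac56(1+u)+\phi'-\frac{\Psi(S)}{u}
 \ge\frac{5u}{6}+\frac1{3u}-3\eps-2\eta
 \ge\frac{\sqrt{10}}3-3\eps-2\eta\ge1+3\eps
\]
for large $m$. This proves the claim.
\end{proof}

Summing Claim~\ref{clm:step} over $v$ and using \eqref{eq:count}, we get $D\Psi\ge r\Psi+(1-4\eps)a_{\cB}+7\eps a_{\cB'}$. Lemma~\ref{lem:potential} gives
\[
 (1-4\eps)\sigma(\cB)+7\eps\,\sigma(\cB')\le\Psi(\varnothing)=1+2\eps.
\]
Let $j=\lceil7\eps r\rceil$. Since $\sigma(\cB')\le\sigma(\cB)$ and $j/r\ge7\eps/(1+3\eps)$,
\[
 \Bigl(1-\frac jr\Bigr)\sigma(\cB)+\frac jr\,\sigma(\cB')\le\frac{1+2\eps}{1+3\eps}<1.
\]
By Lemma~\ref{lem:edge}, there is a partition $V_1,\ldots,V_r$ with $f(V_i)\ge c-7\eps$ for $i\le j$ and $f(V_i)\ge c$ for $i>j$.

Now treat the light vertices independently. Each stays in its class with probability $5/6$, and otherwise is placed in a uniformly random one of the first $j$ classes. Denote the resulting classes by $V_1',\ldots,V_r'$. An edge meeting $V_i\setminus L$ still meets $V_i'$, and any other edge meeting $V_i$ does so with probability at least $5/6$. These edges contribute at least $f(V_i)$ to $\E\,d(V_i')$.

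Suppose that $f(V_i)<c$. Then $i\le j$, and $u(V_i)>1/3$ by \eqref{eq:phi-u}. Each edge missing $V_i$ contains a light vertex, so it meets $V_i'$ with probability at least $1/(6j)$. As $126\eps j\le882\eps^2r+126\eps<1$, we obtain
\[
 \E\,d(V_i')\ge c-7\eps+\frac1{18j}\ge c.
\]
Thus $\E\,d(V_i')\ge c$ for every $i$.

Changing the class of $v\in L$ changes $d(V_i')$ by at most $d(\{v\})$, and $\sum_{v\in L}d(\{v\})^2\le2r\eta$. By McDiarmid's inequality and a union bound, with probability $1-o(1)$ all $r$ classes satisfy $d(V_i')\ge c-\eta^{1/3}$. Since $m'=m-o(m)$, the proof is complete.
\end{proof}

\subsection{An upper bound}

\begin{lemma}\label{lem:example}
Let $3\le j\le r$, and put
\[
 \beta(r,j)=\frac{j-1}{j}\cdot\frac{r+1-j}{2r-j}.
\]
There are simple $r$-graphs with arbitrarily large numbers $m$ of edges in which every $r$-partition has a class missing at least $\beta(r,j)m$ edges.
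\end{lemma}

\begin{proof}[\bf Proof.]
Take disjoint sets $X$ and $Y$, with $|X|=2r-j$ and $Y$ arbitrarily large. The edges are all sets consisting of $r-1$ vertices of $X$ and one vertex of $Y$. Each vertex of $X$ lies in a proportion $\pi=(r-1)/(2r-j)$ of the edges. Write $\beta=\beta(r,j)=(1-\pi)(1-1/j)$. Since $j\ge3$, we have $\pi(j-1)\ge1$, and so
\[
 1-\beta=\frac{1+\pi(j-1)}{j}\ge\frac2j.
\]

Suppose that every class of a partition $V_1,\ldots,V_r$ misses fewer than $\beta m$ edges. Let $y_i=|V_i\cap Y|/|Y|$. If $|V_i\cap X|=1$, then $(1-\pi)(1-y_i)<\beta$, so $y_i>1/j$. If $V_i\cap X=\varnothing$, then $1-y_i<\beta$, so $y_i>2/j$. Let $s_1$ and $s_0$ be the numbers of classes of these two kinds. Counting $X$ gives $2r-j\ge2r-s_1-2s_0$, that is, $s_1+2s_0\ge j$. Hence $\sum_iy_i>(s_1+2s_0)/j\ge1$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:upper}.]
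Let $s=\sqrt{2r}$ and $j=\lceil s\rceil$, so that $3\le j\le r$. The first factor of $\beta(r,j)$ increases with $j$ and the second decreases. As $s\le j\le s+1$,
\[
 \beta(r,j)\ge\frac{s-1}{s}\cdot\frac{s(s-2)}{2(s^2-s-1)}\ge\frac{s-2}{2s}=\frac12-\frac1{\sqrt{2r}}.
\]
Lemma~\ref{lem:example} now gives the first assertion.

For the second, it suffices to show that $\beta(r,5)>(1-1/r)^r$ for $r\ge17$. Both $\beta(r,5)=\frac{4(r-4)}{5(2r-5)}$ and $(1-1/r)^r$ increase with $r$, and the latter is less than $1/e$. The ranges $r=17$, $18\le r\le21$ and $r\ge22$ are therefore covered, respectively, by
\[
 \beta(17,5)>0.358>\Bigl(\frac{16}{17}\Bigr)^{17},\qquad
 \beta(18,5)>0.361>\Bigl(\frac{20}{21}\Bigr)^{21},\qquad
 \beta(22,5)>0.369>\frac1e.\qedhere
\]
\end{proof}

\section*{Declaration on the Use of AI}

The proofs and the text of this paper were produced by an AI system.

\end{document}
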